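\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\Ch}{\mathbf{Ch}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\Sph}{\mathbf{Sph}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
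\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gl}{\mathfrak{gl}(1|1)}
\numberwithin{equation}{section}

\title{A categorified Drinfeld double for $\gl$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Drinfeld center of the category of chain complexes of abelian groups consists of duchain complexes subject to an invertibility condition, and its braiding is the $R$-matrix of quantum $\gl$. We categorify this fact: the Drinfeld center of the monoidal $(\infty,2)$-category of chain complexes of stable $\infty$-categories is the $(\infty,2)$-category of spherical complexes. Thus a complex has a coherent half-braiding exactly when its differentials are spherical, and the half-braiding is then unique. This gives the higher tensor product for $\gl$ a fully coherent braiding, as called for by the program of Crane and Frenkel.
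\end{abstract}

\tableofcontents

\section{Introduction}

A duchain complex is a chain complex $(X,d)$ with a second differential $\delta$ of degree $+1$. By the Dwyer-Kan correspondence \cite{DK85}, paracyclic abelian groups amount to connective duchain complexes for which $\id-d\delta$ and $\id-\delta d$ are invertible. Equivalently, their product
\[
\kappa=\id-d\delta-\delta d
\]
is invertible, so that $X$ is a parachain complex in the sense of \cite{GJ93}. The same condition answers a question about tensor products:

\begin{theorem*}
The Drinfeld center of $\Ch(\mathbf{Ab})$ is the category of duchain complexes with $\kappa$ invertible. For $x\in X_i$ and $y\in Y_j$ the half-braiding of $X$ is
\begin{equation}\label{R}
c(y\otimes x)=(-1)^{ij}\big(\kappa^jx\otimes y+(-1)^i\kappa^{j-1}\delta x\otimes dy\big).
\end{equation}
\end{theorem*}

This is an instance of Drinfeld's double construction, for the Hopf algebra which governs chain complexes \cite{Pa81}. A chain complex is a graded representation of the positive part $\gl^+$. The equation $d\delta+\delta d=\id-\kappa$ is, up to rescaling, the defining relation of quantum $\gl$, and \eqref{R} is its $R$-matrix.

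Heine \cite{He23} found that, upon categorification, the datum of $\delta$ turns into a property:

\begin{theorem*}[\cite{He23}]
The $\infty$-category of $2$-duplicial stable $\infty$-categories is equivalent to that of connective chain complexes of stable $\infty$-categories whose differentials $d$ have right adjoints $\delta$, with chain maps commuting with these adjoints.
\end{theorem*}

Such a complex is called spherical \cite{CDW23} if the functors $\cof(d\delta\to\id)$ and $\fib(\id\to\delta d)$ are invertible. Connective spherical complexes were recently shown to correspond to $2$-paracyclic objects \cite{He26}.

We apply Heine's idea to a problem in higher representation theory. The program of Crane and Frenkel \cite{CF94} asks for a categorification of the braided monoidal category of representations of a quantum group. For $\gl^+$, Khovanov \cite{Kh14} defined $2$-representations, which are categories with an endofunctor whose square is null-homotopic. Manion and Rouquier \cite{MR20} constructed their tensor product and showed that it governs the gluing of surfaces in Heegaard Floer theory, as a first step of this program for $\gl$. In the derived and weight-graded setting, where we work throughout, $2$-representations are chain complexes of stable $\infty$-categories. Their tensor product is the coproduct totalization of \cite{CDW23}, which Shende and Zhou identified with the product coming from the gluing of surfaces \cite[Theorem 1.12]{SZ26}. The categories underlying $X\otimes Y$ depend on the differentials and on the order of the factors. To our knowledge it has remained open for which $2$-representations this product can be braided, and whether a coherent braiding exists. Our main result answers both questions:

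\begin{theorem*}
Let $\Ch$ be the monoidal $(\infty,2)$-category of $\Z$-graded chain complexes of stable $\infty$-categories. The forgetful functor from its Drinfeld center induces an equivalence
\[
\mathcal{Z}(\Ch)\simeq\Sph
\]
onto the $(\infty,2)$-category of spherical complexes, chain maps commuting with the right adjoints, and all $2$-morphisms. In particular, the tensor product extends to a braided (that is, $\mathbb{E}_2$-) monoidal structure on $\Sph$. On Grothendieck groups the braiding is given by \eqref{R}.
\end{theorem*}

No boundedness or finiteness is assumed, and the theorem also holds for linear and for graded categories.

Categorified $R$-matrices are known on particular categorified tensor products; see \cite{We17} for simple Lie algebras and \cite{EPV19} for the vector representation of $\gl$ and its dual. A fully coherent braiding on complexes of Soergel bimodules was constructed in \cite{LMRSW24}, also by means of centralizers. For categorical complexes, the closest result is that the totalization of a spherical cube is spherical \cite[Proposition 5.4.4]{CDW23}. We claim no novelty for the tensor product itself, but we construct it afresh, since the proof rests on a uniqueness property of it.

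Section \ref{classical} recalls the classical computation, and Section \ref{prelim} fixes our framework. In Section \ref{cones} we study the two mapping cones of the identity of a complex and show that they agree precisely for spherical complexes. Section \ref{tensor} builds the tensor product from these cones. In Section \ref{center} we prove the main result, and we end with an outlook.

\section{The classical center}\label{classical}

This section serves only as a guide and is not used in the proofs.

Let $S^n$ be the complex with one generator in degree $n$. Let $D^n$ have generators $e$ and $de$ in degrees $n$ and $n-1$. Given a half-braiding $c_Y:Y\otimes X\to X\otimes Y$, consider $Y=D^1$. Naturality along $S^0\to D^1$ gives $c(de\otimes x)=x\otimes de$, and we define operators $\kappa$ and $\delta$ by
\[
c(e\otimes x)=(-1)^i\kappa x\otimes e+\delta x\otimes de,\qquad x\in X_i.
\]
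This is a chain map if and only if $\kappa=\id-d\delta-\delta d$, and it is invertible if and only if $\kappa$ is. Multiplicativity on $D^1\otimes D^1$ gives $\delta^2=0$. Every element of $Y_j$ is the image of the generator of $D^j\cong D^1\otimes S^{j-1}$, which forces \eqref{R}.

So $\delta$ records an isomorphism under $X$ between the two cones $D^1\otimes X$ and $X\otimes D^1$. We will see that there is at most one such isomorphism between the categorified cones.

\section{$\infty$-categorical preliminaries}\label{prelim}

\subsection{Modules and linear functors}

The $\infty$-category $\St$ of small stable $\infty$-categories and exact functors is presentably symmetric monoidal. We fix a commutative $\St$-algebra $(\V,\odot,\one)$ in presentable $\infty$-categories. The introduction concerns $\V=\St$; linear or graded stable $\infty$-categories give further examples.

A \emph{module} is a presentable $\V$-module, and a \emph{linear functor} is a colimit-preserving $\V$-linear functor. Modules form a closed symmetric monoidal $\infty$-category with tensor product $\otimes_\V$, internal hom $\Lin$ and mapping spaces $\Map$. Each module $\B$ is an $(\infty,2)$-category with stable morphism categories $\B(A,B)$, exact composition, and all weighted limits and colimits. Linear functors are exact on morphism categories.

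An \emph{element} of $A\in\B$ is an object of $\B(W,A)$ for variable $W$. The functors $\B(W,-)$ preserve weighted limits and jointly detect equivalences, as well as units and counits of adjunctions. We may therefore define morphisms by formulas on elements and check these properties in $\St$.

We use the following standard facts.

\begin{enumerate}[(A)]
\item The cofiber $B\to B/A$ of $f:A\to B$ identifies $\B(B/A,W)$ with the full subcategory of those $g\in\B(B,W)$ with $gf\simeq0$.

\item Linear functors preserve the two comma objects $\{(a,b,b\to fa)\}$ and $\{(a,b,fa\to b)\}$ of $f:A\to B$. The first is also the universal object receiving morphisms $\lambda$ from $A$ and $j$ from $B$ together with a $2$-morphism $\lambda\to jf$, where $\lambda a=(a,fa,\id)$ and $jb=(0,b,0)$. This is lax additivity \cite{CDW24}. It holds because a comma object is a recollement with gluing functor $f$ \cite[A.8]{Lu17}, which is expressed by adjunctions and fiber sequences.

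\item For $I=[1]$ or $I=\Z$, a morphism of $\Fun(I,\B)$ has a right adjoint if and only if its components do and the mates of its naturality squares are invertible. We then say that the transition maps \emph{commute with the right adjoints}. The adjoint is computed pointwise.

\item Let $A$ be an associative algebra in a monoidal $\infty$-category. If the unit and the product $B\otimes B\to A$ factor through a monomorphism $B\to A$, then $B$ is a subalgebra in a unique way. Indeed, in the monoidal slice category over $A$ \cite[2.2.2]{Lu17}, all spaces of maps $B^{\otimes r}\to B$ are contractible.
\end{enumerate}

\subsection{Chain complexes}

Let $\Ch(\B)\subset\Fun(\Z^{\mathrm{op}},\B)$ be the full subcategory on which $d^2\simeq0$. It is closed under limits, colimits and the action of $\V$. The category $\Z$ is free on its consecutive arrows. Hence a chain map is just a family of morphisms $f_n$ with equivalences $f_{n-1}d\simeq df_n$, and no further coherence data occur.

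We write $\Ch=\Ch(\V)$, and define $S^n,D^n\in\Ch$ as before with $\one$ in place of $\Z$. Then $S^n$ is the cofiber of $D^{n-1}\to D^n$. For each module $\M$ we have
\begin{equation}\label{families}
\Lin(\M,\Ch)\simeq\Ch(\Lin(\M,\V)).
\end{equation}
A statement about complexes in all modules thus applies to linear functors into $\Ch$. This is how we will obtain naturality.

\begin{lemma}\label{free}
The assignment $F\mapsto(\dots\to F(D^n)\to F(D^{n+1})\to\dots)$ identifies $\Lin(\Ch,\B)$ with the full subcategory of cochain complexes in $\Fun(\Z,\B)$.
\end{lemma}

\begin{proof}
The module $\Fun(\Z^{\mathrm{op}},\V)$ is free on the category $\Z$. Its generator $G^n$ is $\one$ in all degrees $\leq n$, and $D^n=G^n/G^{n-2}$. By (A), $\Ch$ is its localization at the maps $V\odot G^n\to V\odot D^n$ for $V\in\V$. A linear functor inverts these if and only if it sends each $G^{n-2}\to G^n$ to zero.
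\end{proof}

\begin{definition}
A complex $X\in\Ch(\B)$ is \emph{spherical} if every differential has a right adjoint $\delta$ and the endomorphisms
\[
T=\cof(\epsilon:d\delta\to\id),\qquad C=\fib(\eta:\id\to\delta d)
\]
of each $X_n$ are invertible. We let $\Sph\subset\Ch$ consist of the spherical complexes, the chain maps commuting with the right adjoints, and all $2$-morphisms.
\end{definition}

\begin{lemma}\label{kappa}
Suppose that the differentials of $X$ have right adjoints. Then $\epsilon$ lifts uniquely to $\mu:d\delta\to C$, and $\kappa=\cof\mu$ satisfies $TC\simeq\kappa\simeq CT$. In particular, $X$ is spherical if and only if $\kappa$ is invertible in each degree.
\end{lemma}

\begin{proof}
The spectrum of maps $d\delta\to\delta d$ vanishes by adjunction and $d^2\simeq0$. This gives the unique lift. Since also $\delta^2\simeq0$, the maps $d\delta C\to d\delta$ and $Cd\delta\to d\delta$ are invertible. Under these equivalences both $\epsilon C$ and $C\epsilon$ are lifts of $\epsilon$, and their cofibers are $TC$ and $CT$.
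\end{proof}

\section{The categorified mapping cones}\label{cones}

\subsection{Left and right cones}

The following are instances of the lax mapping cones of \cite{CDW23,CDW24}.

\begin{definition}
For $X\in\Ch(\B)$ we define complexes $LX$ and $RX$ by the comma objects
\begin{align*}
(LX)_n&=\{(x,z,\beta)\mid x\in X_n,\ z\in X_{n-1},\ \beta:z\to dx\},&d(x,z,\beta)&=(z,0),\\
(RX)_n&=\{(x,y,\alpha)\mid x\in X_n,\ y\in X_{n-1},\ \alpha:dx\to y\},&d(x,y,\alpha)&=(y,0).
\end{align*}
We omit the third entry when its source or target is zero. The formula $x\mapsto(x,dx,\id)$ defines chain maps $\lambda:X\to LX$ and $\iota:X\to RX$.
\end{definition}

In both cases let $p$ be the first projection and $jz=(0,z)$. Put $q=\fib\beta$ on $LX$ and $q=\cof\alpha$ on $RX$. Then $qj\simeq\id$, $q\lambda\simeq0$ and $q\iota\simeq0$, and in each degree there are fiber sequences
\begin{equation}\label{sequences}
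jq\to\id\to\lambda p\quad\text{on }LX,\qquad \iota p\to\id\to jq\quad\text{on }RX.
\end{equation}
By (A), the maps $q$ identify the cofibers
\[
\sigma X=LX/X,\qquad \tau X=RX/X
\]
with the complexes having $X_{n-1}$ in degree $n$ and differentials $d[-1]$ and $d[1]$, respectively. So $\sigma$ and $\tau$ are autoequivalences.

By (B), these constructions commute with linear functors $\B\to\B'$ applied degreewise. Applying them to $\id_\Ch$, viewed as a complex through \eqref{families}, we see that $L$, $R$, $\sigma$ are linear endofunctors of $\Ch$ and that $\lambda$, $\iota$, $q$ are linear transformations.

\begin{definition}
A chain map $u:X\to P$ is a \emph{right cone} if it is equivalent under $X$ to $\iota:X\to RX$.
\end{definition}

Note that $\iota\dashv p$ in each degree, with invertible unit. The next lemma is a form of Kelly's doctrinal adjunction \cite{Ke74}.

\begin{lemma}\label{recognition}
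Let $u:X\to P$ be a chain map such that each $u_n$ has a right adjoint $\rho$ with invertible unit. Consider the chain maps $\varphi:P\to RX$ under $X$ for which each equivalence $\id\simeq p\varphi_nu_n$ is the unit of an adjunction $u_n\dashv p\varphi_n$. They form a contractible space, and
\begin{equation}\label{phi}
\varphi(a)=(\rho a,\ \rho da,\ d\rho a\to\rho da),
\end{equation}
where the last entry is adjoint to $ud\rho a\simeq du\rho a\to da$.
\end{lemma}

\begin{proof}
A chain map $W\to RX$ consists of triples $(f_n,g_n,df_n\to g_n)$ and equivalences between $(f_{n-1}d,g_{n-1}d,df_{n-1}d\to g_{n-1}d)$ and $(g_n,0)$. Such an equivalence amounts to an equivalence $f_{n-1}d\simeq g_n$ and the condition $g_{n-1}d\simeq0$. The condition follows from $g_{n-1}\simeq f_{n-2}d$. So, naturally in $W$, the space of chain maps $W\to RX$ is the space of families
\[
f_n:W_n\to X_n,\qquad\theta_n:df_n\to f_{n-1}d.
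\]
The map $\iota$ corresponds to $(\id,\id)$.

A map $P\to RX$ under $X$ is thus such a family, with equivalences $\id\simeq f_nu_n$ and identifications of $\theta_nu_n$ with $\id_d$. If the equivalences are to be units, then they and the $f_n$ are unique up to contractible choice. Moreover $-\circ f_n$ is then left adjoint to $-\circ u_n$. So restriction along $u_n$ is an equivalence from the space of maps $df_n\to f_{n-1}d$ to the space of maps $d\to f_{n-1}du_n$. Hence $\theta_n$ together with its identification is unique as well. By the triangle identities it is the mate in \eqref{phi}.
\end{proof}

\begin{corollary}\label{conecor}
\begin{enumerate}[$(1)$]
\item A chain map is a right cone if and only if it satisfies the hypothesis of Lemma \ref{recognition} and $\varphi$ is an equivalence.
\item The source and the cofiber each define an equivalence from the space of right cones in $\Ch(\B)$ to the space $\Ch(\B)^{\simeq}$ of complexes.
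\item Linear functors $\B\to\B'$, applied degreewise, preserve right cones.
\item For $I=[1]$ or $\Z$, a map in $\Ch(\Fun(I,\B))$ is a right cone if and only if it is so pointwise and the transition maps commute with the right adjoints $\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every equivalence $P\to RX$ under $X$ lies in the contractible space of Lemma \ref{recognition}. This proves (1), and shows that the space of automorphisms of $RX$ under $X$ is contractible. As $\tau$ is an equivalence, (2) follows. Part (3) follows from (B), and (4) from (1) and (C).
\end{proof}

\subsection{The equivalence $L\circ R\simeq R\circ L$}

\begin{lemma}\label{interchange}
If $u$ is a right cone, then so are $Lu$ and $\sigma^nu$ for all $n\in\Z$. The maps $\lambda:u\to Lu$ and $q:Lu\to\sigma u$ commute with the right adjoints.
\end{lemma}

\begin{proof}
We may take $u=\iota:X\to RX$. A morphism $(y',w,\alpha')\to(y,0)$ in $RX$ is just a morphism $y'\to y$. Likewise a morphism $(z,0)\to(y',v,\beta')$ in $LX$ is just a morphism $z\to y'$. The elements of $(LRX)_n$ and of $(RLX)_n$ are therefore, respectively, the diagrams
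\[
a=(x;\ dx\to y\leftarrow y';\ dy'\to w),\qquad (x;\ dx\leftarrow z\to y';\ v\to dy'),
\]
with $x\in X_n$ and $y'\in X_{n-1}$. In these terms $L\iota(x,z,\beta)=(x;\ dx=dx\leftarrow z;\ dz=dz)$. The space of maps from $L\iota(x_0,z_0,\beta_0)$ to $a$ is
\[
\Map(x_0,x)\times_{\Map(z_0,y)}\Map(z_0,y').
\]
So $L\iota$ has the right adjoint $\rho a=(x,z,z\to dx)$ with $z=dx\times_yy'$, and the unit is invertible.

We have $da=(y';\ dy'\to w\leftarrow0;\ 0\to0)$, so $\rho da=(y',v,v\to dy')$ with $v=\fib(dy'\to w)$. The mate $d\rho a=(z,0)\to\rho da$ is the $y'$-component of the counit, which is the projection $z\to y'$. Thus $\varphi$ replaces the cospan by its pullback span and the arrow $dy'\to w$ by its fiber. By stability it is an equivalence, so $L\iota$ is a right cone.

For $b=(x,y,\alpha)$ in $RX$ we have $\lambda b=(x;\ dx\to y=y;\ dy\to0)$, hence $\rho\lambda b=(x,dx,\id)$. The mate $\lambda pb\to\rho\lambda b$ is obtained by applying $\rho\lambda$ to the counit $\iota x\to b$, so it is invertible. Therefore $\lambda:u\to Lu$ is a right cone in $\Ch(\Fun([1],\B))$.

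Applying the linear endofunctor $(A\to B)\mapsto(B\to B/A)$ of $\Fun([1],\B)$ shows the same for $q:Lu\to\sigma u$. In particular $\sigma$ preserves right cones. So does $\sigma^{-1}$, because every right cone on $\sigma X$ is equivalent to $\sigma\iota$.
\end{proof}

\subsection{The equivalence $LX\simeq RX$}

We now categorify the isomorphism of Section \ref{classical}, with a right adjoint in the role of $\delta$. For complexes with two terms, the following is closely related to the characterizations of spherical functors in \cite{AL17,DKSS24}.

\begin{proposition}\label{spherical}
The map $\lambda:X\to LX$ is a right cone if and only if $X$ is spherical. In this case the equivalence $\varphi:LX\to RX$ fits into fiber sequences
\begin{equation}\label{phiseq}
\iota\delta z\to\varphi(0,z)\to(0,\kappa z).
\end{equation}
\end{proposition}

\begin{proof}
The second projection of $(LX)_n$ has the right adjoint $j$, and its composite with $\lambda$ is $d$. So if $\lambda$ has right adjoints, then $d$ does too. Conversely, if $d\dashv\delta$, then $\lambda$ has the right adjoint
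\[
\rho(x,z,\beta)=x\times_{\delta dx}\delta z,
\]
with invertible unit. We may thus assume that these adjoints exist. Formula \eqref{phi} gives
\[
\varphi(x,0)=(Cx,0),\qquad\varphi(0,z)=(\delta z,Cz,\mu).
\]
Here the third entry is the map $\mu$ of Lemma \ref{kappa}, since its composite with $Cz\to z$ is the counit. Now \eqref{sequences} gives \eqref{phiseq}, and the map $\sigma X\to\tau X$ induced by $\varphi$ is $\kappa$ in each degree. So if $\varphi$ is an equivalence, then $X$ is spherical.

Conversely, let $X$ be spherical. We may assume that $X$ is a complex in $\St$. It suffices to show that $\varphi$ is fully faithful. Indeed, its image then contains all $\iota x$ and, by \eqref{phiseq}, all $(0,\kappa z)$, and these generate $(RX)_n$.

Write $\map$ for mapping spectra, and for $a,b\in(LX)_n$ put
\[
K(a,b)=\cof\big(\map(a,b)\to\map(\varphi a,\varphi b)\big).
\]
This is exact in both variables. Every $(x,z,\beta)$ is an extension of $(0,z)$ by $(x,0)$. We show $K=0$ in four steps.

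(1) \emph{$K(-,(0,z))=0$.} We have $\map((x',z',\beta),(0,z))=\map(z',z)$ and
\[
\map\big((x'',y,\alpha),\varphi(0,z)\big)=\map(x'',\delta z)\times_{\map(dx'',Cz)}\map(y,Cz).
\]
Since $\map(dx'',\delta dz)=0$, we have $\map(dx'',Cz)\simeq\map(dx'',z)$. The first leg of the pullback is then the adjunction equivalence, so the pullback is $\map(y,Cz)$. The second entry of $\varphi(x',z',\beta)$ is $Cz'$, and $C$ is fully faithful. This proves (1).

(2) \emph{$K((x,0),-)=0$ and $K((0,dx),-)=0$.} We have $K((x,0),(x',0))=0$ because $C$ is fully faithful. With (1) this gives the first claim. The adjunctions $\lambda\dashv\rho=p\varphi$ and $\iota\dashv p$ give $K(\lambda x,-)=0$. The fiber sequence $(x,0)\to\lambda x\to(0,dx)$ yields the second claim.

(3) \emph{$K(-,(\delta w,0))=0$.} Let $b=(\delta w,\fib\epsilon_w,\fib\epsilon_w\to d\delta w)$. Then
\[
\rho b=\fib(\delta w\to\delta d\delta w\to\delta w)=0.
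\]
So $b$ is right orthogonal to $\lambda X_n$, and $\varphi b$ is right orthogonal to $\iota X_n$. Maps into these objects may therefore be computed in the quotients by $X_n$, on which $\varphi$ induces the equivalence $\kappa$. Hence $K(-,b)=0$, and (1) gives the claim.

(4) \emph{The spectrum $k(z,x)=K((0,z),(x,0))$ vanishes.} It sits in a natural fiber sequence
\[
\map(\delta z,Cx)\to k(z,x)\to\map(z,dx).
\]
By (2) and (3), the maps $Cx\to x$ and $z\to Tz$ induce equivalences
\[
k(Tz,Cx)\to k(Tz,x)\to k(z,x).
\]
By the triangle identities, the maps $dCx\to dx$ and $\delta z\to\delta Tz$ are null. Take a homotopy class of $k(Tz,Cx)$. Its image in $k(Tz,x)$ maps to zero in $\map(Tz,dx)$, so it lifts to $\map(\delta Tz,Cx)$. This lift maps to zero in $\map(\delta z,Cx)$. The composite equivalence is thus zero on homotopy groups, and $k(z,x)=0$.

Steps (1), (2) and (4) give $K=0$.
\end{proof}

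\section{The categorified tensor product}\label{tensor}

\subsection{The construction}

\begin{definition}\label{tensordef}
The \emph{tensor product} $\otimes:\Ch\otimes_\V\Ch\to\Ch$ is the linear functor which corresponds, under Lemma \ref{free} in the first variable, to the cochain complex with terms and differentials
\[
D^{n+1}\otimes Y=L\sigma^nY,\qquad L\sigma^{n-1}Y\xrightarrow{\ q\ }\sigma^nY\xrightarrow{\ \lambda\ }L\sigma^nY.
\]
\end{definition}

Taking cofibers, we find $S^n\otimes Y=\sigma^nY$, and the inclusion $S^n\to D^{n+1}$ induces $\lambda$. In particular $S^0\otimes Y\simeq Y$. For $Y=S^0$ the cochain complex is $(D^n)_n$ itself, so $X\otimes S^0\simeq X$ naturally in $X$.

\begin{proposition}\label{total}
The term $(X\otimes Y)_n$ is the universal object of $\V$ equipped with morphisms
\[
\boxtimes:X_i\odot Y_j\to(X\otimes Y)_n\qquad(i+j=n)
\]
and with $2$-morphisms $dx\boxtimes y\to(x\boxtimes dy)[1-i]$ defined on $X_i\odot Y_j$ for $i+j=n+1$. For objects $x:\one\to X_i$ and $y:\one\to Y_j$ we have the Leibniz rule
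\begin{equation}\label{leibniz}
d(x\boxtimes y)\simeq\fib\big(dx\boxtimes y\to(x\boxtimes dy)[1-i]\big).
\end{equation}
\end{proposition}

\begin{proof}
The universal object is a weighted colimit, hence linear in $X$ and in $Y$. By Lemma \ref{free} it suffices to compare both sides on the $D^i$, compatibly with the maps $D^i\to D^{i+1}$.

For $X=D^i$ the data consist of morphisms $de\boxtimes-$ on $Y_{n-i+1}$ and $e\boxtimes-$ on $Y_{n-i}$, and a $2$-morphism $de\boxtimes y\to(e\boxtimes dy)[1-i]$. The only other $2$-morphism has source zero. By (B), the universal object is $(L\sigma^{i-1}Y)_n$, with $de\boxtimes y=\lambda y$ and $e\boxtimes y=(0,y)$. The map $D^i\to D^{i+1}$ kills $\lambda y$ and sends $(0,y)$ to $\lambda y$. So it induces $\lambda q$, as required.

An object $x$ is the image of $e$ under a chain map $D^i\to X$. For $x=e$, formula \eqref{leibniz} is the fiber sequence $(y,0)\to\lambda y\to(0,dy[1-i])$.
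\end{proof}

Up to conventions, these are the terms of the coproduct totalization of \cite{CDW23}, and \eqref{leibniz} is the cone formula for the diagonal action in \cite{MR20}.

\subsection{Conical functors}

\begin{definition}
A linear functor $F:\Ch\to\Ch(\B)$ is \emph{conical} if $F(S^n)\to F(D^{n+1})$ is a right cone for each $n\in\Z$.
\end{definition}

The identity of $\Ch$ is conical, since $RS^n\simeq D^{n+1}$.

\begin{lemma}\label{conical}
Evaluation at $S^0$ is an equivalence from the space of conical functors $\Ch\to\Ch(\B)$ to $\Ch(\B)^\simeq$.
\end{lemma}

\begin{proof}
Let $M^n=F(D^n)$ be the cochain complex of a linear functor $F$, and let $Q^n=M^n/M^{n-1}=F(S^n)$. By (A), the differential factors uniquely through a map $u^n:Q^n\to M^{n+1}$, and the cofiber of $u^n$ is $Q^{n+1}$. Conversely, maps $u^n:Q^n\to M^{n+1}$ with equivalences $\cof u^n\simeq Q^{n+1}$ compose to a cochain complex. Again by (A), this complex has $M^n/M^{n-1}=Q^n$.

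By Lemma \ref{free}, the space of linear functors is therefore the limit of the zigzag
\[
\cdots\xleftarrow{\ \mathrm{source}\ }\mathrm{Ar}\xrightarrow{\ \cof\ }\Ch(\B)^\simeq\xleftarrow{\ \mathrm{source}\ }\mathrm{Ar}\xrightarrow{\ \cof\ }\cdots,
\]
where $\mathrm{Ar}$ is the space of arrows of $\Ch(\B)$. The conical functors are obtained by replacing $\mathrm{Ar}$ with the space of right cones. All maps of the zigzag then become equivalences, by Corollary \ref{conecor}(2).
\end{proof}

\begin{lemma}\label{preserve}
Let $X:\M\to\Ch$ be linear and let $Y\to P$ be a right cone in $\Lin(\N,\Ch)$. Then $X\otimes Y\to X\otimes P$ is a right cone in $\Lin(\M\otimes_\V\N,\Ch)$.
\end{lemma}

\begin{proof}
Restriction along $X$ is a linear functor on the coefficients in \eqref{families}. By Corollary \ref{conecor}(3) we may thus assume $X=\id_\Ch$. By Lemma \ref{free}, the coefficients are then cochain complexes in $\Lin(\N,\V)$. The map in question has components $L\sigma^nY\to L\sigma^nP$ and transition maps $\lambda q$. We conclude by Lemma \ref{interchange} and Corollary \ref{conecor}(4).
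\end{proof}

\begin{proposition}\label{rigid}
For every module $\M$ the map
\[
\Map(\M,\Ch)\to\Map(\M\otimes_\V\Ch,\Ch)\simeq\Map(\Ch,\Lin(\M,\Ch)),\qquad X\mapsto X\otimes-,
\]
is an equivalence onto the components consisting of conical functors.
\end{proposition}

\begin{proof}
The functor $X\otimes-$ is conical by Lemma \ref{preserve}, applied to $S^n\to D^{n+1}$. Since $X\otimes S^0\simeq X$, the map is a section of the equivalence of Lemma \ref{conical}.
\end{proof}

\begin{corollary}
The tensor product makes $\Ch$ an associative algebra in modules, with unit $S^0$.
\end{corollary}

\begin{proof}
By Proposition \ref{rigid}, $X\mapsto X\otimes-$ is a monomorphism from $\Ch$ to the algebra $\Lin(\Ch,\Ch)$. The unit factors through it because the identity is conical. For the product, take $\M=\Ch\otimes_\V\Ch$. The functor $W\mapsto X\otimes(Y\otimes W)$ is conical by two applications of Lemma \ref{preserve}, so the product factors too. By (D), $\Ch$ is a subalgebra. Evaluation at $S^0$ identifies its product with $\otimes$, and its unit constraints with those following Definition \ref{tensordef}.
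\end{proof}

\section{The categorified center}\label{center}

\subsection{The equivalence $\mathcal{Z}(\Ch)\simeq\Sph$}

The Drinfeld center $\mathcal{Z}(\Ch)$ is the module of linear $\Ch$-bimodule endofunctors of $\Ch$. It is an $\mathbb{E}_2$-algebra in modules, and evaluation at the unit is a linear monoidal functor $U:\mathcal{Z}(\Ch)\to\Ch$; see \cite[5.3.1]{Lu17} and \cite{BFN10}. The bar resolution gives
\[
\mathcal{Z}(\Ch)\simeq\Tot\Lin(\Ch^{\otimes_\V\bullet},\Ch),
\]
and $U$ is the projection to degree $0$. The first and last cofaces send $F$ to $Y_0\otimes F(Y_1,\dots,Y_r)$ and $F(Y_0,\dots,Y_{r-1})\otimes Y_r$. The inner cofaces multiply adjacent arguments, and the codegeneracies insert the unit. A lift of $X$ along $U$ is a coherent half-braiding on $X$.

\begin{theorem}\label{lifts}
For every module $\M$, composition with $U$ is an equivalence from $\Map(\M,\mathcal{Z}(\Ch))$ onto the components of
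\[
\Map(\M,\Ch)\simeq\Ch(\Lin(\M,\V))^\simeq
\]
consisting of spherical complexes.
\end{theorem}

\begin{proof}
We have $\Map(\M,\mathcal{Z}(\Ch))=\Tot E^\bullet$ for the cosimplicial space
\[
E^r=\Map(\M\otimes_\V\Ch^{\otimes_\V r},\Ch).
\]
We first claim that the two cofaces $-\otimes X$ and $X\otimes-$ of $X\in E^0$ lie in the same component if and only if $X$ is spherical. Both take the value $X$ at $S^0$, and the second is conical. By Lemma \ref{conical}, they are equivalent if and only if the first is conical. By Definition \ref{tensordef}, this says that each $\lambda:\sigma^nX\to L\sigma^nX$ is a right cone. Shifting $d$ does not change $T$ or $C$, so the claim follows from Proposition \ref{spherical}.

Let $H^r\subset E^r$ be the union of the components of the functors
\[
(Y_1,\dots,Y_r)\mapsto X\otimes Y_1\otimes\dots\otimes Y_r,\qquad X\text{ spherical}.
\]
These subspaces are preserved by all cosimplicial operators. For the first coface this follows from the claim, and for the others from associativity and unitality. The degree $0$ part of a point of $\Tot E^\bullet$ has equivalent cofaces, so it lies in $H^0$. The degree $r$ part is equivalent to an iterated coface of the degree $0$ part, so it lies in $H^r$. Hence $\Tot E^\bullet=\Tot H^\bullet$.

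The last coface $H^r\to H^{r+1}$ is surjective on components by definition. It is an inclusion of components by Proposition \ref{rigid}, applied to $\M\otimes_\V\Ch^{\otimes_\V r}$. So it is an equivalence. The operator $H^r\to H^0$ is a retraction of an iterated last coface, hence also an equivalence. By two out of three, all operators of $H^\bullet$ are equivalences. Since $\Delta$ is weakly contractible, $\Tot H^\bullet\simeq H^0$.
\end{proof}

\begin{theorem}\label{main}
The functor $U$ induces an equivalence of $(\infty,2)$-categories $\mathcal{Z}(\Ch)\simeq\Sph$. Hence $\Sph$ is an $\mathbb{E}_2$-algebra in modules, and its inclusion into $\Ch$ is monoidal.
\end{theorem}

\begin{proof}
Apply Theorem \ref{lifts} to the free modules on $I=[0]$ and $I=[1]$, for which $\Lin(\M,\V)=\Fun(I,\V)$. By (C), a spherical complex in $\Fun([1],\V)$ is a chain map between spherical complexes which commutes with the right adjoints. So $U$ is an equivalence onto $\Sph$ on underlying $\infty$-categories.

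It remains to treat $2$-morphisms. The space of arrows in $\mathcal{Z}(\Ch)(X,Y)$ is the space of morphisms $[1]\cdot X\to Y$ out of the tensor of $X$ with $[1]$. The linear functor $U$ preserves this tensor. So this space consists of those chain maps $f:[1]\cdot UX\to UY$ which commute with the right adjoints.

The two inclusions $UX\to[1]\cdot UX$ commute with the right adjoints, as they come from the center. In each degree, restriction along them detects invertibility of $2$-morphisms. Since mates are compatible with pasting, $f$ commutes with the right adjoints if and only if its two restrictions do. Thus $U$ is fully faithful on morphism categories.
\end{proof}

\begin{corollary}
Tensor products of spherical complexes are spherical. For spherical $X$, the braid group on $m$ strands acts coherently on the complex $X^{\otimes m}$. The connective spherical complexes form a braided monoidal subcategory of $\Sph$.
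\end{corollary}

\begin{proof}
The first two claims follow from Theorem \ref{main}. For the third, Proposition \ref{total} shows that connective complexes are closed under $\otimes$.
\end{proof}

\subsection{The categorified $R$-matrix}

For $A\in\V$ let $K_0(A)$ be the Grothendieck group of $\V(\one,A)$. If $X$ is spherical, then $K_0(X)$ is a duchain complex, on which the functor $\kappa$ of Lemma \ref{kappa} acts as $\id-d\delta-\delta d$. Let $c:-\otimes X\simeq X\otimes-$ be the half-braiding of $X$. Its restriction to $\Sph$ is the braiding.

\begin{proposition}\label{Rprop}
Let $X$ be spherical and $Y$ any complex. For objects $x$ of $X_i$ and $y$ of $Y_j$ we have, in $K_0((X\otimes Y)_{i+j})$,
\[
[c(y\boxtimes x)]=(-1)^{ij}\big([\kappa^jx\boxtimes y]+(-1)^i[\kappa^{j-1}\delta x\boxtimes dy]\big).
\]
\end{proposition}

\begin{proof}
By naturality we may take $Y=D^{n+1}$ and $y=e$, where $j=n+1$. Let $s_n$ be the generator of $S^n$. By Proposition \ref{total}, $-\boxtimes s_n$ identifies $X_i$ with $(X\otimes S^n)_{i+n}$.

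By Lemma \ref{preserve}, $X\otimes D^{n+1}\simeq R(X\otimes S^n)$, naturally in an arbitrary complex $X$. Here $x\boxtimes de=\iota(x\boxtimes s_n)$. We have $p(x\boxtimes e)=0$, as this holds for degree reasons in the universal case $X=D^i$. The second entry of $x\boxtimes e$ is $pd(x\boxtimes e)$, so \eqref{leibniz} gives
\[
x\boxtimes e=(0,x\boxtimes s_n)[-i].
\]

The equivalence $c_{D^{n+1}}:L\sigma^nX\to R(X\otimes S^n)$ extends $c_{S^n}$. By Lemma \ref{recognition} it is $R(c_{S^n})\circ\varphi$. The differential of $\sigma^nX$ has the right adjoint $\delta[n]$. So \eqref{phiseq} yields
\begin{equation}\label{recursion}
[c(e\boxtimes x)]=(-1)^n[\iota c(s_n\boxtimes\delta x)]+[(0,c(s_n\boxtimes\kappa x))].
\end{equation}
Define automorphisms $g_n$ of $K_0(X_i)$ by $[c(s_n\boxtimes x)]=g_n[x]\boxtimes s_n$. Then $g_0=\id$ by unitality. Projecting \eqref{recursion} to $X\otimes S^{n+1}$ gives $g_{n+1}=(-1)^ig_n\kappa$. Hence $g_n=(-1)^{in}\kappa^n$ for all $n\in\Z$. Substituting this into \eqref{recursion} proves the formula.
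\end{proof}

Together with Theorem \ref{main}, this proves the main result stated in the introduction.

\begin{example}
Let $k$ be a field, and let $\V$ consist of the idempotent complete stable $\infty$-categories linear over perfect complexes of graded vector spaces. Write $t$ for the class of the grading shift $\langle1\rangle$. For a variable $u$ of weight $1$, let $V$ be the complex
\[
d=-\otimes_{k[u]}k:\ \mathrm{Perf}^{\mathrm{gr}}(k[u])\to\mathrm{Perf}^{\mathrm{gr}}(k)
\]
in degrees $1$ and $0$. The adjoint $\delta$ is restriction of scalars. We find $C=\langle1\rangle$ on $V_1$ and $T=\langle1\rangle[2]$ on $V_0$, so $V$ is spherical.

The classes $v_1=[k[u]]$ and $v_0=[k]$ satisfy $dv_1=v_0$ and $\delta v_0=(1-t)v_1$, and $\kappa=t$. Proposition \ref{Rprop} gives
\begin{align*}
c(v_0\boxtimes v_0)&=v_0\boxtimes v_0,&c(v_1\boxtimes v_0)&=t\,v_0\boxtimes v_1+(1-t)\,v_1\boxtimes v_0,\\
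c(v_0\boxtimes v_1)&=v_1\boxtimes v_0,&c(v_1\boxtimes v_1)&=-t\,v_1\boxtimes v_1.
\end{align*}
This is the $R$-matrix of the vector representation of quantum $\gl$. Its degree $1$ part is the Burau matrix.
\end{example}

\section{Outlook}

Invariants of links require duals and a ribbon twist in addition to a braiding. We have not constructed these, nor have we compared the braid group action on $V^{\otimes m}$ with the bimodules of tangle Floer homology \cite{EPV19}. A candidate for the twist comes from the paracyclic correspondence, which yields a circle action on connective spherical complexes \cite{He26}. This suggests the following:

\begin{conjecture*}
The $\mathbb{E}_2$-structure on $\Sph$ extends to a framed $\mathbb{E}_2$-structure. After a shift of degrees, its circle action restricts to that of \cite{He26}.
\end{conjecture*}

\end{document}
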